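\documentclass[12pt]{amsart}
\usepackage[top=3.2cm,bottom=3.8cm,left=3cm,right=2cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\s}{\mathbb{S}^{n-1}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf Global convergence of the iterated intersection body operators of all orders}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
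\end{center}

\vskip 15pt

\begin{center}
\begin{minipage}{15cm}
{\bf Abstract:} Let $K$ be any star body in $\Rn$, $n\geq 3$, and let $I_i$ be the intersection body operator of order $i$. We prove that, after dilation, the iterates $I_i^mK$ converge to a ball if $i\in\{1,\ldots,n-2\}$. If $i=n-1$, the even iterates converge to an ellipsoid and the odd ones to its polar. The optimal rates are $(\frac{i}{n-1})^m$ and $(\frac{3}{n+1})^m$, respectively. This strengthens the classifications of the solutions of $I_i^2K=cK$ by Lin and Xiong and by Milman, Shabelman and Yehudayoff, and makes the local attraction theorem of Fish, Nazarov, Ryabogin and Zvavitch global. As applications, we determine the periodic points of every period and bound the Banach--Mazur distance from $I^mK$ to the ball.
\end{minipage}
\end{center}

\vskip 20pt
\section{\bf Introduction}

A \emph{star body} in $\Rn$ is a set $K=\{ru: u\in\s,\ 0\leq r\leq\rho_K(u)\}$ whose \emph{radial function} $\rho_K$ is positive and continuous on the unit sphere $\s$. We write $V_k$ for $k$-dimensional volume, $B_n$ for the unit ball and $\omega_n=V_n(B_n)$. The $j$-th \emph{dual volume} of $K$ is $\widetilde V_j(K)=\frac1n\int_{\s}\rho_K^j(u)\,du$.

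For $i\in\{1,\ldots,n-1\}$, the \emph{intersection body of order $i$} of $K$ is the star body $I_iK$ with
\[
\rho_{I_iK}(u)=\frac{1}{n-1}\int_{\s\cap u^\perp}\rho_K^i(v)\,dv,\qquad u\in\s .
\]
The operator $I=I_{n-1}$, for which $\rho_{IK}(u)=V_{n-1}(K\cap u^\perp)$, is due to Lutwak \cite{Lutwak} and is basic to the solution of the Busemann--Petty problem. The lower orders are due to Zhang \cite{Zhang}. See \cite[Chapter 8]{Gardner} for background.

Gardner \cite[Problems 8.6 and 8.7]{Gardner} asked when $I_i^2K$ or $I_iK$ is homothetic to $K$. For dilates, the answer was found by Milman, Shabelman and Yehudayoff in the top order and by Lin and Xiong in the others.

\begin{theorem}[{\cite[Theorem 1.1]{MSY}}]\label{A}
For $n\geq3$, a star body $K$ in $\Rn$ satisfies $I^2K=cK$ with some $c>0$ exactly when it is an origin-symmetric ellipsoid.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{LX}}]\label{B}
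For $n\geq3$ and $1\leq i\leq n-2$, a star body $K$ in $\Rn$ satisfies $I_i^2K=cK$ with some $c>0$ exactly when it is an origin-symmetric ball.
\end{theorem}

These theorems describe the orbits that close up after two steps. Earlier, Fish, Nazarov, Ryabogin and Zvavitch \cite{FNRZ} had shown that $I^mK\to B_n$ in the Banach--Mazur distance when $K$ is close enough to $B_n$. They also raised the first of the following problems. The second, which contains the first, is the global version of their theorem.

\begin{problem}\label{P1}
Does $I$ have periodic points other than ellipsoids?
\end{problem}

\begin{problem}\label{P2}
Let $1\leq i\leq n-1$. Do the dilates of $I_i^mK$ approach a ball or an ellipsoid as $m\to\infty$, for every star body $K$?
\end{problem}

Spektor \cite{Spektor} recently showed that near the ball $I$ contracts the non-ellipsoidal part of a body by a factor $\frac{3}{n+1}+o(1)$. Y.~Lin \cite{YLin} classified the periodic points of a different family, the bi-dual intersection operators, and proved that their iterates converge near the ball. His Lyapunov inequality also applies to $I^2$, so together with Theorem \ref{A} it answers Problem \ref{P1}. Neither paper proves convergence for bodies far from an ellipsoid.

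We solve Problem \ref{P2} for all orders. Let $K_m$ be the dilate of $I_i^mK$ with $\widetilde V_{i+1}(K_m)=\omega_n$.

\begin{thm}\label{main}
Let $K$ be a star body in $\Rn$, $n\geq3$, with $\max\rho_K\leq M\min\rho_K$. There is a constant $C=C(n,M)$ with the following properties.
\begin{enumerate}
\item If $i\in\{1,\ldots,n-2\}$, then
\[
\|\rho_{K_m}-1\|_\infty\leq C\Big(\frac{i}{n-1}\Big)^m,\qquad m\geq0 .
\]
\item If $i=n-1$, then there is an origin-symmetric ellipsoid $E$ of volume $\omega_n$ such that
\[
\|\rho_{K_m}-\rho_{E_m}\|_\infty\leq C\Big(\frac{3}{n+1}\Big)^m,\qquad m\geq0,
\]
where $E_m=E$ for even $m$, and $E_m$ is the polar body $E^\circ$ for odd $m$.
\end{enumerate}
For each $k$, the same estimates hold in $C^k(\s)$ for $m\geq m_0(n,k)$, with $C=C(n,k,M)$. Neither $\frac{i}{n-1}$ nor $\frac{3}{n+1}$ can be replaced by a smaller number.
\end{thm}

Convergence in fact needs only $0<\widetilde V_{i+1}(K)<\infty$. Let $\R f(u)$ be the \emph{mean value} of $f$ on $\s\cap u^\perp$, and put
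\[
Tf=\R(f^i),\qquad\text{so that}\qquad \rho_{I_iK}=\omega_{n-1}T\rho_K .
\]
All $L^p$ norms on $\s$ refer to the rotation invariant probability measure.

\begin{thm}\label{rough}
Let $n\geq3$ and $i\in\{1,\ldots,n-1\}$. Let $\rho\in L^{i+1}(\s)$ be non-negative and non-zero, and set $h_m=T^m\rho/\|T^m\rho\|_{i+1}$. If $i\leq n-2$, then $h_m\to1$ in $L^n$. If $i=n-1$, then $h_{2m}\to\rho_E$ and $h_{2m+1}\to\rho_{E^\circ}$ in $L^n$ for some origin-symmetric ellipsoid $E$.
\end{thm}

Theorem \ref{B} is the case $q=2$, $i\leq n-2$ of the first corollary, for positive continuous $\rho$.

\begin{cor}\label{periodic}
Let $\rho$ be as in Theorem \ref{rough} and let $q\geq1$ be an integer. If $i=n-1$ and $q$ is even, then $T^q\rho=c\rho$ for some $c>0$ if and only if $\rho$ is the radial function of an origin-symmetric ellipsoid. In all other cases, $T^q\rho=c\rho$ for some $c>0$ if and only if $\rho$ is constant.
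\end{cor}

The second corollary concerns the \emph{Banach--Mazur distance}
\[
d_{BM}(K,L)=\inf\{b/a:\ aL\subseteq AK\subseteq bL \text{ for some } A\in GL(n)\}.
\]

\begin{cor}\label{BM}
For every star body $K$ in $\Rn$, $n\geq3$, there is a constant $C$ such that
\[
d_{BM}(I^mK,B_n)\leq1+C\Big(\frac3{n+1}\Big)^m,\qquad m\geq0 .
\]
If $K$ is an origin-symmetric convex body, then $C$ depends only on $n$.
\end{cor}

We now outline the proof and indicate what is borrowed. Theorems \ref{A} and \ref{B} are used as inputs and are not reproved.

First, $\lambda_m=\|Th_m\|_{i+1}$ is non-decreasing. This is the monotonicity behind Boyd's power method \cite{Boyd} and the Lyapunov inequality of \cite{YLin}; we need a quantitative form of it. For $i\leq n-2$ the orbit is precompact, and Theorem \ref{B} identifies its limit.

For $i=n-1$, compactness fails because of the action of $SL(n)$. An orbit could a priori approach a radial sum of $N\geq2$ ellipsoids that drift apart from each other, and Theorem \ref{A} does not exclude this. Our second step shows that such sums are the only obstruction. It follows Struwe's scheme \cite{Struwe}, and rests on a short Fourier analytic proof that a body with a large intersection body has a substantial part in an ellipsoid. Concentration results of this kind for the Euclidean Radon transform go back to Christ \cite{Christ}.

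Third, we prove a one-sided {\L}ojasiewicz inequality near these sums (Theorem \ref{Loj}). It holds because the interaction between distinct ellipsoids has a favourable sign, and it forces $(h_{2m})$ to be a Cauchy sequence. The idea is modelled on Brendle's treatment of the Yamabe flow \cite{Brendle}. For related work on other operators, see Lu \cite{Lu} on the iteration attached to the critical Hardy--Littlewood--Sobolev inequality, and Galanos \cite{Galanos} on a flow for the planar Radon transform.

Finally, the rates come from linearization at the ball, as in \cite{FNRZ,Spektor}. The constants $C$ are obtained by compactness and are not explicit.

Section \ref{S2} collects the properties of $\R$ that we need. Theorems \ref{main} and \ref{rough} are proved in Section \ref{S3}, and the corollaries in Section \ref{S4}.

\vskip 10pt
\section{\bf Preliminaries}\label{S2}

Throughout, $n\geq3$ and $n'=\frac{n}{n-1}$. The symbol $\int f$ denotes the mean of $f$ over $\s$. Constants $C$ may change from line to line, but never depend on $m$.

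\subsection{The spherical Radon transform and its compactness}\
\vskip 5pt

The operator $\R$ is positive and self-adjoint, commutes with rotations, preserves the mean, and is a contraction on every $L^p$. It acts on the space $\Hh_k$ of spherical harmonics of degree $k$ as multiplication by a number $\nu_k$. Here $\nu_k=0$ for odd $k$, and
\begin{equation}\label{mult}
\nu_0=1,\qquad \nu_{k+2}=-\frac{k+1}{k+n-1}\,\nu_k\quad\text{for even }k;
\end{equation}
see \cite[Lemma 3.4.7]{Groemer}. In particular, $\nu_2=-\frac1{n-1}$, $\nu_4=\frac{3}{n^2-1}$, and $|\nu_k|$ decreases strictly along even $k$, with $|\nu_k|=O(k^{-(n-2)/2})$.

Let $H^s$, $s\geq0$, be the Sobolev space on $\s$, normed by $\|(1-\Delta)^{s/2}f\|_2$. We use the Kato--Ponce product estimate \cite{KP}
\[
\|fg\|_{H^s}\leq C\big(\|f\|_\infty\|g\|_{H^s}+\|g\|_\infty\|f\|_{H^s}\big).
\]
Together with the decay of $\nu_k$, it gives the smoothing property (cf.\ \cite[Proposition A.5]{MSY})
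\begin{equation}\label{smooth}
\|Tf\|_{H^{s+(n-2)/2}}\leq C\|f\|_\infty^{i-1}\|f\|_{H^s}.
\end{equation}

The Busemann intersection inequality for star bodies \cite[Corollary 9.4.5]{Gardner} states that $V_n(IK)/V_n(K)^{n-1}$ is maximal for $K=B_n$. By positivity of $\R$ and density, it is equivalent to
\begin{equation}\label{Bus}
\|\R F\|_n\leq\|F\|_{n'},\qquad F\in L^{n'} .
\end{equation}
Thus $T$ is a continuous polynomial map of $L^n$ into itself for each $i\leq n-1$.

Let $P_\delta=e^{\delta\Delta}$ be the heat semigroup on $\s$, and put $D_\delta=(\Id-P_\delta)\R$.

\begin{lem}\label{compact}
Let $1\leq b<n$ and $a>n'$. As $\delta\to0^+$, the norms of $D_\delta:L^{n'}\to L^b$ and $D_\delta:L^a\to L^n$ tend to $0$. Consequently $\R:L^{n'}\to L^b$ and $\R:L^a\to L^n$ are compact.
\end{lem}

\begin{proof}
Since $\nu_k\to0$, we have $\|D_\delta\|_{L^2\to L^2}\to0$. Also $\|D_\delta\|_{L^1\to L^1}\leq2$, so $\|D_\delta\|_{L^{n'}\to L^{n'}}\to0$ by the Riesz--Thorin theorem. By \eqref{Bus}, $\|D_\delta\|_{L^{n'}\to L^n}\leq2$. H\"older's inequality now gives the first claim, and the second follows by duality. Finally, $P_\delta\R$ maps $L^1$ boundedly into $C^1$, so $\R$ is a norm limit of compact operators in both cases.
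\end{proof}

\subsection{The action of $SL(n)$}\
\vskip 5pt

For $A\in SL(n)$, write $\bar A=A^{-T}$ and
\[
\pi_Af(u)=\frac1{|A^{-1}u|}f\Big(\frac{A^{-1}u}{|A^{-1}u|}\Big),\qquad U_A=\pi_A1 .
\]
Then $\pi_A\pi_B=\pi_{AB}$ and $\pi_A\rho_K=\rho_{AK}$. So $U_A$ and $U_{\bar A}$ are the radial functions of $AB_n$ and its polar. We have $V_n(AK)=V_n(K)$ and $I(AK)=\bar A\,IK$ \cite[Theorem 8.1.6]{Gardner}. Hence $\pi_A$ is an isometry of $L^n$, and polarization and density give, for $f_1,\ldots,f_n\in L^n$,
\begin{equation}\label{cov}
\int\prod_{k=1}^n\pi_Af_k=\int\prod_{k=1}^nf_k,\qquad
\R\Big(\prod_{k=1}^{n-1}\pi_Af_k\Big)=\pi_{\bar A}\R\Big(\prod_{k=1}^{n-1}f_k\Big).
\end{equation}

If $S$ is a symmetric traceless matrix, then uniformly on $\s$,
\begin{equation}\label{tangent}
U_{\exp(tS)}(u)=1+t\,u\cdot Su+O(t^2).
\end{equation}
The functions $u\mapsto u\cdot Su$ form exactly the space $\Hh_2$.

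\subsection{Regularity of solutions in $L^n$}\
\vskip 5pt

For $O\in SO(n)$, put $f_O=f\circ O$ and
\[
[f]=\sup_{O\neq\Id}\frac{\|f_O-f\|_n}{\|O-\Id\|}.
\]
If $f\in L^n$ and $[f]<\infty$, then $f\in W^{1,n}(\s)$, because the rotation fields span every tangent space. Since $n>\dim\s$, Morrey's inequality shows that $f$ is continuous and
\begin{equation}\label{Morrey}
\|f\|_\infty\leq C(\|f\|_n+[f]).
\end{equation}

\begin{lem}\label{diff}
Let $\mathcal C\subseteq L^n$ be precompact and let $\eta>0$. There is a constant $C$ such that
\[
\|(Tf)_O-Tf\|_n\leq\eta\|f_O-f\|_n+C\|O-\Id\|,\qquad f\in\mathcal C,\ O\in SO(n).
\]
\end{lem}

\begin{proof}
We have $(Tf)_O-Tf=\R(W\varphi)$, where $\varphi=f_O-f$ and $W=\sum_{k=0}^{i-1}f_O^kf^{i-1-k}$. As $i-1\leq n-2$, the functions $W$ form a precompact subset of $L^{n/(n-2)}$. Hence $W=W_1+W_2$ with $\|W_1\|_{n/(n-2)}\leq\eta/4$ and $|W_2|\leq C_1$, where $C_1$ does not depend on $f$ or $O$. By \eqref{Bus} and Lemma \ref{compact}, for a fixed small $\delta$,
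\[
\|D_\delta(W\varphi)\|_n\leq2\|W_1\varphi\|_{n'}+C_1\|D_\delta\|_{L^n\to L^n}\|\varphi\|_n\leq\eta\|\varphi\|_n .
\]
The remaining part of $\R(W\varphi)$ is $(P_\delta Tf)_O-P_\delta Tf$. It is bounded by $C\|O-\Id\|$, since the functions $P_\delta Tf$ are bounded in $C^1$.
\end{proof}

This allows us to apply Theorems \ref{A} and \ref{B} to weak limits. For a related smoothness theorem in Euclidean space, see \cite{CX}.

\begin{lem}\label{class}
Let $f,g\in L^n$ be non-negative, with $f\neq0$, and suppose that $Tf=\lambda g$ and $Tg=\lambda f$ for some $\lambda>0$. If $i\leq n-2$, then $f$ and $g$ are constant. If $i=n-1$ and $\lambda=1$, then $(f,g)=(U_A,U_{\bar A})$ for some $A\in SL(n)$.
\end{lem}

\begin{proof}
Apply Lemma \ref{diff} to $f$ and to $g$ with $\eta=\lambda/2$, and add the two inequalities. This gives $[f]+[g]<\infty$. So $f$ and $g$ are continuous, and the equations hold everywhere.

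Positivity follows as in \cite{MSY,LX}. If $f(u)=0$, then $g$ vanishes on $u^\perp$, and hence $f$ vanishes on $v^\perp$ for every unit vector $v\perp u$. These hyperplanes cover $\Rn$, which contradicts $f\neq0$.

Thus $f=\rho_K$ for a star body $K$ with $I_i^2K=cK$. For $i\leq n-2$, Theorem \ref{B} applies. For $i=n-1$, Theorem \ref{A} gives $f=aU_A$ with $a>0$. If $\lambda=1$, then $f=T^2f=a^{(n-1)^2}U_A$ by \eqref{cov}. So $a=1$ and $g=U_{\bar A}$.
\end{proof}

\vskip 10pt
\section{\bf The proof of main results}\label{S3}

\subsection{A monotone quantity along the orbit}\
\vskip 5pt

Put $p=i+1$ and $p'=p/i$. With $h_m$ as in Theorem \ref{rough}, let $\lambda_m=\|Th_m\|_p$, so that
\[
Th_m=\lambda_mh_{m+1},\qquad \|h_m\|_p=\|h_m^i\|_{p'}=1 .
\]
These are well defined. Indeed, $\int Th_m=\int h_m^i>0$, and $\lambda_m\leq1$ by \eqref{Bus}, since $p\leq n$ and $p'\geq n'$.

\begin{lem}\label{mono}
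The sequence $\lambda_m$ is non-decreasing, with a limit $\lambda\in(0,1]$, and
\begin{equation}\label{incr}
\|h_{m+3}-h_{m+1}\|_p^2\leq C(\lambda_{m+1}-\lambda_m),\qquad m\geq0 .
\end{equation}
\end{lem}

\begin{proof}
Write $a=h_m$ and $b=h_{m+2}$. Since $\R$ is self-adjoint,
\[
\lambda_m=\int h_{m+1}^i\,Th_m=\int h_m^i\,Th_{m+1}=\lambda_{m+1}\int a^ib .
\]
Let $W=\sum_{k=0}^{i-1}a^kb^{i-1-k}$. Integrating the relation
\[
ia^p+b^p-pa^ib=(a-b)^2\sum_{k=0}^{i-1}(k+1)a^kb^{i-1-k}\geq W(a-b)^2,
\]
we obtain $\int W(a-b)^2\leq p(1-\lambda_m/\lambda_{m+1})$. In particular, $\lambda_m\leq\lambda_{m+1}$.

Next, $a^i-b^i=W(a-b)$ and $\|W\|_{p/(i-1)}\leq i$, where $p/0=\infty$. By H\"older's inequality,
\[
\|a^i-b^i\|_{p'}^2\leq\|W\|_{p/(i-1)}\int W(a-b)^2\leq\frac{ip}{\lambda_0}(\lambda_{m+1}-\lambda_m).
\]
Finally, $h_{m+1}$ and $h_{m+3}$ have norm one, so
\[
\lambda_m\|h_{m+1}-h_{m+3}\|_p\leq2\|\lambda_mh_{m+1}-\lambda_{m+2}h_{m+3}\|_p=2\|\R(a^i-b^i)\|_p\leq2\|a^i-b^i\|_{p'} .\qedhere
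\]
\end{proof}

\subsection{Decomposition of approximate solutions into ellipsoids}\label{S32}\
\vskip 5pt

In this subsection and the next, $i=n-1$ and $\|\cdot\|=\|\cdot\|_n$.

\begin{lem}\label{conc}
For each $\delta>0$ there is $\eta=\eta(n,\delta)>0$ such that every $f\geq0$ with $\|f\|=1$ and $\|Tf\|>\delta$ satisfies
\[
\sup_{A\in SL(n)}\int fU_A^{n-1}\geq\eta .
\]
\end{lem}

\begin{proof}
The supremum is a $1$-Lipschitz function of $f\in L^n$, so we may assume that $f$ is positive and continuous. Let $K$ be the star body with $\rho_K=\omega_n^{-1/n}f$, which has volume one. Let $L$ be the dilate of $IK$ of volume one. Let $X$ and $Y$ be independent random points, uniform in $K$ and $L$, respectively.

\textbf{Step 1.} We show that $\mathbb P(|X\cdot Y|\leq1)\geq\beta$ for some $\beta=\beta(n,\delta)>0$.

By the Cauchy--Schwarz inequality and Plancherel's theorem, the characteristic function $\chi$ of $X\cdot Y$ satisfies
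\[
|\chi(t)|\leq\int_L|\widehat{1_K}(ty)|\,dy\leq(2\pi/|t|)^{n/2}.
\]
Since $n\geq3$, the function $\min\{1,(2\pi/|t|)^{n/2}\}$ is integrable. Hence $X\cdot Y$ has a continuous density $\psi$, whose modulus of continuity depends only on $n$.

Fix $y\neq0$. Apart from a null set, $K\cap y^\perp$ lies in the interior of $K$. Therefore
\[
\liminf_{t\to0^+}\frac{1}{2t}V_n\big(\{x\in K:|x\cdot y|\leq t\}\big)\geq\frac{V_{n-1}(K\cap y^\perp)}{|y|}.
\]
Fatou's lemma and polar coordinates now give
\[
\psi(0)\geq\int_L\frac{V_{n-1}(K\cap y^\perp)}{|y|}\,dy=\frac{n\omega_n}{n-1}\int\rho_L^{n-1}\rho_{IK}=c_n\|Tf\|>c_n\delta,
\]
where $c_n>0$ depends only on $n$. The claim follows from the modulus of continuity of $\psi$.

\textbf{Step 2.} We find the ellipsoid.

Let $Y_0,\ldots,Y_n$ be independent copies of $Y$, independent also of $X$. By Jensen's inequality,
\[
\mathbb P\big(|X\cdot Y_j|\leq1\text{ for all }j\big)\geq\beta^{n+1}.
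\]
Let $\Theta$ be the largest of the $n+1$ numbers $|\det(Y_k)_{k\neq j}|$; it is positive almost surely. If it is attained at $j$, then by Cramer's rule $Y_j$ lies in the parallelotope $\sum_{k\neq j}[-Y_k,Y_k]$, of volume $2^n\Theta$. The density of $Y_j$ is at most $1$, so $\mathbb P(\Theta\leq\kappa)\leq(n+1)2^n\kappa$ for all $\kappa>0$. Choose $\kappa$ so that this bound equals $\beta^{n+1}/2$. Then there are $y_1,\ldots,y_n$ with $|\det(y_1,\ldots,y_n)|>\kappa$ and
\[
V_n\big(\{x\in K:|x\cdot y_j|\leq1,\ j=1,\ldots,n\}\big)\geq\beta^{n+1}/2 .
\]
This set lies in the ellipsoid $\{x:\sum_j(x\cdot y_j)^2\leq n\}$, which equals $R\,AB_n$ with $A\in SL(n)$ and $R\leq\sqrt n\,\kappa^{-1/n}$. Hence
\[
\beta^{n+1}/2\leq\omega_n\int\min\{\rho_K,RU_A\}^n\leq\omega_n^{1-1/n}R^{n-1}\int fU_A^{n-1}.\qedhere
\]
\end{proof}

For $f,g\in L^n$, define the \emph{residual} and the \emph{energy} by
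\[
r(f,g)=\|Tf-g\|+\|Tg-f\|,\qquad
\E(f,g)=\int g^{n-1}\R(f^{n-1})-\frac{n-1}{n}\int(f^n+g^n).
\]
For $\bA=(A_1,\ldots,A_N)\in SL(n)^N$, write $U_j=U_{A_j}$ and $W_j=U_{\bar A_j}$. Thus $TU_j=W_j$ and $TW_j=U_j$. Set
\[
\sigma_\bA=\sum_jU_j,\qquad\tau_\bA=\sum_jW_j,\qquad\eps(\bA)=\sum_{j\neq k}\int U_j^{n-1}U_k .
\]
We call $\eps(\bA)$ the \emph{interaction}. By self-adjointness, $\int W_j^{n-1}W_k=\int U_jU_k^{n-1}$. So the $W_j$ have the same interaction as the $U_j$.

\begin{lem}\label{inter}
Write $\sigma=\sigma_\bA$, $\tau=\tau_\bA$ and $\eps=\eps(\bA)$. For every integer $1\leq l\leq n$,
\begin{equation}\label{cross}
\Big\|\sigma^l-\sum_jU_j^l\Big\|_{n/l}\leq N^l\eps^{l/n},\qquad
\Big\|\tau^l-\sum_jW_j^l\Big\|_{n/l}\leq N^l\eps^{l/n}.
\end{equation}
Moreover,
\begin{equation}\label{sign}
\E(\sigma,\tau)\geq-\frac{n-2}{n}N+\eps .
\end{equation}
\end{lem}

\begin{proof}
For \eqref{cross} we may assume $N\geq2$. At a given point of $\s$, let $a\geq b$ be the two largest of the values $U_j$. Then $\sigma^l-\sum_jU_j^l$ is a sum of at most $N^l$ monomials, each at most $a^{l-1}b$. Also,
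\[
(a^{l-1}b)^{n/l}\leq a^{n-1}b\leq\sum_{j\neq k}U_j^{n-1}U_k .
\]
This proves the first inequality, and the second is proved in the same way.

Let $F=\sum_jU_j^{n-1}$ and $G=\sum_jW_j^{n-1}$, so that $\R F=\tau$ and $\R G=\sigma$. Expanding the inequality $\int(\tau^{n-1}-G)\,\R(\sigma^{n-1}-F)\geq0$ gives
\[
\int\tau^{n-1}\R(\sigma^{n-1})\geq\int\sigma^n+\int\tau^n-\int G\tau=\int\sigma^n+\int\tau^n-N-\eps .
\]
Since $n\geq3$, the monomials $U_j^{n-1}U_k$, for ordered pairs $j\neq k$, are distinct terms in the expansion of $\sigma^n$. Each has coefficient $n$. So $\int\sigma^n\geq N+n\eps$, and likewise $\int\tau^n\geq N+n\eps$. Therefore $\E(\sigma,\tau)\geq\frac2n(N+n\eps)-N-\eps$, which is \eqref{sign}.
\end{proof}

\begin{thm}\label{decomp}
Let $f_m,g_m\geq0$ be bounded in $L^n$, with $r(f_m,g_m)\to0$. After passing to a subsequence, there are an integer $N\geq0$ and $\bA_m\in SL(n)^N$ such that
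\[
\|f_m-\sigma_{\bA_m}\|+\|g_m-\tau_{\bA_m}\|+\eps(\bA_m)\to0 .
\]
In particular, $\|f_m\|^n\to N$ along this subsequence.
\end{thm}

\begin{proof}
The last assertion follows from \eqref{cross} with $l=n$. For the rest, we use induction on an integer $k$ with $\limsup\|f_m\|^n<k$; the case $k=0$ is vacuous. If $f_m\to0$ along a subsequence, then so does $g_m$, and we take $N=0$.

Otherwise, $\|f_m\|\leq\|g_m\|^{n-1}+o(1)$ shows that $\liminf\|Tf_m\|=\liminf\|g_m\|>0$. By Lemma \ref{conc}, there are $\eta>0$ and $Q_m\in SL(n)$ with $\int f_mU_{Q_m}^{n-1}\geq\eta$ for large $m$. By \eqref{cov}, neither the hypothesis nor the conclusion changes if $(f_m,g_m)$ is replaced by $(\pi_{Q_m}^{-1}f_m,\pi_{\bar Q_m}^{-1}g_m)$. So we may assume that $\int f_m\geq\eta$.

Now $f_m=Tg_m+o(1)$ and $g_m=Tf_m+o(1)$. By Lemma \ref{compact}, along a subsequence $f_m\to f$ and $g_m\to g$, both in $L^{n-1}$ and almost everywhere. Then $f,g\in L^n$, $Tf=g$, $Tg=f$ and $\int f\geq\eta$. Lemma \ref{class} gives $(f,g)=(U_A,U_{\bar A})$. After one more change of position, we may assume that $f=g=1$.

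Put $\tilde f_m=(f_m-1)_+$ and $\tilde g_m=(g_m-1)_+$. By dominated convergence, $f_m=1+\tilde f_m+o(1)$ in $L^n$. Moreover, $\tilde f_m$ is bounded in $L^n$ and tends to $0$ almost everywhere, so $\tilde f_m\to0$ in $L^b$ for each $b<n$. In particular, $\tilde f_m^{\,l}\to0$ in $L^{n'}$ for $1\leq l\leq n-2$. The binomial formula and \eqref{Bus} give
\[
Tf_m=1+T\tilde f_m+o(1)\ \text{ in }L^n,\qquad\|f_m\|^n=1+\|\tilde f_m\|^n+o(1).
\]
The same holds for $g_m$. Hence $r(\tilde f_m,\tilde g_m)\to0$ and $\limsup\|\tilde f_m\|^n<k-1$.

The induction hypothesis provides a tuple $\tilde\bA_m$ for $(\tilde f_m,\tilde g_m)$. Let $\bA_m=(\Id,\tilde\bA_m)$. Since $\tilde f_m\to0$ in $L^{n-1}$, each of the positive summands of $\sigma_{\tilde\bA_m}$ tends to $0$ in $L^{n-1}$. So its interaction with $U_{\Id}=1$ tends to $0$, and $\eps(\bA_m)\to0$.
\end{proof}

\subsection{A one-sided {\L}ojasiewicz inequality}\
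\vskip 5pt

\begin{thm}\label{Loj}
Let $f_m,g_m\geq0$ be bounded in $L^n$. Suppose that $r_m=r(f_m,g_m)\to0$ and $\|f_m\|^n\to N>0$. Then there is a constant $C$ such that, for all large $m$,
\[
d_m:=-\frac{n-2}{n}N-\E(f_m,g_m)\leq Cr_m^2 .
\]
\end{thm}

\begin{proof}
Suppose not. Passing to a subsequence, we may assume that $d_m>0$ and $r_m^2/d_m\to0$. By Theorem \ref{decomp}, $N$ is an integer. For $\bA\in SL(n)^N$, put
\[
t_m(\bA)=\|f_m-\sigma_\bA\|+\|g_m-\tau_\bA\|,\qquad
\Lambda_m(\bA)=t_m(\bA)+\eps(\bA)^{1/n'} .
\]
By the same theorem, $\inf\Lambda_m\to0$ along a further subsequence. We choose an almost minimizer of $\Lambda_m$, and reach a contradiction by improving it.

\textbf{Step 1.} The choice of the almost minimizer.

The energy is a continuous polynomial on $L^n\times L^n$, with derivative
\[
D\E(f,g)[\xi,\zeta]=(n-1)\int f^{n-2}\xi\,(Tg-f)+(n-1)\int g^{n-2}\zeta\,(Tf-g).
\]
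Since $\|\sigma_\bA\|,\|\tau_\bA\|\leq N$, Taylor's formula at $(f_m,g_m)$ gives
\[
\E(\sigma_\bA,\tau_\bA)\leq\E(f_m,g_m)+C\big(r_m^2+t_m(\bA)^2\big),
\]
with $C$ independent of $\bA$. We combine this with \eqref{sign} and $r_m^2=o(d_m)$. For large $m$, we obtain
\begin{equation}\label{key}
\tfrac12d_m+\eps(\bA)\leq Ct_m(\bA)^2\qquad\text{for all }\bA\in SL(n)^N .
\end{equation}
In particular, $\inf\Lambda_m>0$. Choose $\bA_m$ with $\Lambda_m(\bA_m)\leq2\inf\Lambda_m$. From now on we drop the index $m$ from $A_j$, $U_j$, $W_j$, $\sigma$, $\tau$, $\eps=\eps(\bA_m)$ and $t=t_m(\bA_m)$.

We have $0<t\to0$. As $2/n'>1$ for $n\geq3$, \eqref{key} implies
\begin{equation}\label{small}
r_m=o(t),\qquad\eps^{1/n'}=O(t^{2/n'})=o(t).
\end{equation}

\textbf{Step 2.} Linearization.

Let $\xi_m=(f_m-\sigma)/t$ and $\zeta_m=(g_m-\tau)/t$, which have norm at most one. In $L^n$,
\[
g_m=Tf_m+O(r_m)=T\sigma+(n-1)t\,\R(\sigma^{n-2}\xi_m)+O(t^2+r_m).
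\]
By \eqref{Bus} and \eqref{cross} with $l=n-1$, we have $T\sigma=\tau+O(\eps^{1/n'})$. By \eqref{cross} with $l=n-2$, the weight $\sigma^{n-2}$ may be replaced by $\sum_jU_j^{n-2}$ at the cost of an error $o(t)$. So \eqref{small} and \eqref{cov} yield
\[
\zeta_m=(n-1)\sum_j\R(U_j^{n-2}\xi_m)+o(1)=(n-1)\sum_j\pi_{\bar A_j}\R(\pi_{A_j}^{-1}\xi_m)+o(1).
\]
The symmetric identity holds for $\xi_m$. Pass to a subsequence along which, for each $j$,
\[
\pi_{A_j}^{-1}\xi_m\rightharpoonup y_j,\qquad\pi_{\bar A_j}^{-1}\zeta_m\rightharpoonup z_j\qquad\text{weakly in }L^n .
\]
Since $\R$ is compact on $L^n$, we conclude that, in norm,
\begin{equation}\label{lin}
\xi_m=(n-1)\sum_j\pi_{A_j}\R z_j+o(1),\qquad
\zeta_m=(n-1)\sum_j\pi_{\bar A_j}\R y_j+o(1).
\end{equation}

\textbf{Step 3.} We show that $y_k\in\Hh_2$ and $z_k=-y_k$ for each $k$.

If $j\neq k$ and $\varphi$ is bounded, then by \eqref{cov},
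\[
\|\pi_{A_k}^{-1}\pi_{A_j}\varphi\|_1\leq\|\varphi\|_\infty\int U_k^{n-1}U_j\leq\|\varphi\|_\infty\,\eps\to0 .
\]
These operators are isometries of $L^n$, so by density $\pi_{A_k}^{-1}\pi_{A_j}\varphi\rightharpoonup0$ for every $\varphi\in L^n$. The same is true for $\pi_{\bar A_k}^{-1}\pi_{\bar A_j}$. Apply $\pi_{A_k}^{-1}$ and $\pi_{\bar A_k}^{-1}$ to the two identities in \eqref{lin}, respectively, and take weak limits. This gives
\[
y_k=(n-1)\R z_k,\qquad z_k=(n-1)\R y_k .
\]
By \eqref{mult}, $(n-1)|\nu_l|=1$ only for $l=2$, and $(n-1)\nu_2=-1$. The claim follows.

\textbf{Step 4.} The improvement.

Write $y_j(u)=u\cdot S_ju$ with $S_j$ symmetric and traceless. Let $A_j'=A_j\exp(tS_j)$, so that $\bar A_j'=\bar A_j\exp(-tS_j)$. By \eqref{tangent}, \eqref{lin} and Step 3, in $L^n$,
\begin{align*}
\sigma_{\bA'}&=\sigma+t\sum_j\pi_{A_j}y_j+O(t^2)=f_m+o(t),\\
\tau_{\bA'}&=\tau+t\sum_j\pi_{\bar A_j}z_j+O(t^2)=g_m+o(t).
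\end{align*}
For large $m$ we also have $U_{A_j'}\leq2U_j$, and thus $\eps(\bA')\leq2^n\eps$. By \eqref{small}, $\Lambda_m(\bA')=o(t)$. This contradicts $\inf\Lambda_m\geq\frac12\Lambda_m(\bA_m)\geq\frac t2$.
\end{proof}

\subsection{Proof of Theorem \ref{rough}}\
\vskip 5pt

\begin{proof}[\bf Proof of Theorem \ref{rough}]
\textbf{Step 1.} The case $i\leq n-2$.

Here $p'>n'$. Since $h_{m+1}=\lambda_m^{-1}\R(h_m^i)$ and $\lambda_m\geq\lambda_0$, Lemma \ref{compact} shows that $\{h_m\}_{m\geq1}$ is precompact in $L^n$. Suppose that $h_m\to f$ and $h_{m+1}\to g$ in $L^n$ along a subsequence. By \eqref{incr}, $h_{m+2}\to f$ in $L^p$. Hence $Tf=\lambda g$, $Tg=\lambda f$ and $\|f\|_p=1$. Lemma \ref{class} gives $f=1$. Therefore the whole sequence tends to $1$ in $L^n$.

\textbf{Step 2.} The case $i=n-1$.

Put $a_m=\lambda_m^{-1/(n-2)}$, which decreases to $a=\lambda^{-1/(n-2)}$. Let $f_m=a_mh_m$ and $g_m=a_mh_{m+1}$. Then
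\[
Tf_m=g_m,\qquad Tg_m=a_m\frac{\lambda_{m+1}}{\lambda_m}h_{m+2},\qquad\E(f_m,g_m)=-\frac{n-2}{n}a_m^n .
\]
Write $\delta_m=\lambda-\lambda_m$. By \eqref{incr}, for $m\geq1$,
\[
r(f_m,g_m)^2\leq C\|h_{m+2}-h_m\|_n^2+C(\lambda_{m+1}-\lambda_m)^2\leq C(\delta_{m-1}-\delta_{m+1}).
\]
So Theorem \ref{Loj} applies with $N=a^n$. The derivative of $x^{-n/(n-2)}$ is at most $-\frac n{n-2}$ on $(0,1]$. Thus, for large $m$,
\[
\delta_{m+1}\leq\delta_m\leq\frac{n-2}{n}(a_m^n-a^n)=d_m\leq C(\delta_{m-1}-\delta_{m+1}).
\]
It follows that $\delta_{m+1}\leq\frac{C}{1+C}\delta_{m-1}$, so $\delta_m$ decays geometrically. By \eqref{incr} again,
\[
\sum_m\|h_{m+2}-h_m\|_n<\infty .
\]

Consequently $h_{2m}\to f$ and $h_{2m+1}\to g$ in $L^n$, where $\|f\|_n=1$, $T(af)=ag$ and $T(ag)=af$. By Lemma \ref{class}, $(af,ag)=(U_A,U_{\bar A})$ for some $A\in SL(n)$. Comparing norms gives $a=1$, and the theorem holds with $E=AB_n$.
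\end{proof}

\subsection{Proof of Theorem \ref{main}}\
\vskip 5pt

Fix $k\geq0$ and $s>k+\frac{n-1}2$. Then $H^s$ is an algebra and embeds in $C^k$. Let
\[
\mathcal X=\Big\{w\in H^s:\ w\text{ is even},\ \int w=1\Big\},\qquad\Psi(w)=\frac{Tw}{\int Tw}.
\]
The map $\Psi$ is smooth on the open set of positive functions in $\mathcal X$. We fix the remaining notation according to the order.
\begin{itemize}
\item If $i\leq n-2$, let $\theta=\frac{i}{n-1}$ and $\mathfrak s=\{0\}$. Let $Z$ be the space of even functions in $H^s$ orthogonal to $\Hh_0$.
\item If $i=n-1$, let $\theta=\frac3{n+1}$, and let $\mathfrak s$ be the space of symmetric traceless matrices. Let $Z$ be the space of even functions in $H^s$ orthogonal to $\Hh_0\oplus\Hh_2$.
\end{itemize}
By \eqref{mult}, the operator $i\R$ maps $Z$ into itself with norm $\theta<1$. For $S\in\mathfrak s$, put $\phi_S=U_{\exp S}/\int U_{\exp S}$. Then $\Psi(\phi_S)=\phi_{-S}$.

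\begin{lem}\label{local}
There are a neighbourhood $\mathcal O$ of $1$ in $\mathcal X$ and a constant $C$ with the following property. For each $w\in\mathcal O$ there is $S\in\mathfrak s$ with $\|S\|\leq C$ and
\[
\|\Psi^mw-\phi_{(-1)^mS}\|_{H^s}\leq C\theta^m,\qquad m\geq0 .
\]
\end{lem}

\begin{proof}
By \eqref{tangent} and the inverse function theorem, $(S,z)\mapsto\phi_S+z$ is a smooth chart from a neighbourhood of $0$ in $\mathfrak s\times Z$ to a neighbourhood of $1$ in $\mathcal X$. In this chart $\Psi$ sends $(S,0)$ to $(-S,0)$, and its derivative at the origin sends $(0,z)$ to $(0,i\R z)$. So the image $(S',z')$ of a point $(S,z)$ near the origin satisfies
\begin{equation}\label{chart}
\|S'+S\|+\|z'-i\R z\|_{H^s}\leq C_0\big(\|S\|+\|z\|_{H^s}\big)\|z\|_{H^s}.
\end{equation}

Let $\gamma=\frac{1+\theta}2$. Choose $\delta>0$ so that $3C_0\delta\leq1-\gamma=\gamma-\theta$ and \eqref{chart} holds whenever $\|S\|+\|z\|_{H^s}\leq3\delta$. Let $\mathcal O$ be given by $\|S\|<\delta$ and $\|z\|_{H^s}<\delta$. For $w\in\mathcal O$, let $(S_m,z_m)$ be the coordinates of $w_m=\Psi^mw$. By induction,
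\[
\|S_m\|\leq2\delta,\qquad\|z_m\|_{H^s}\leq\gamma^m\|z_0\|_{H^s},\qquad\|S_{m+1}+S_m\|\leq(1-\gamma)\gamma^m\delta .
\]
Hence $(-1)^mS_m$ has a limit $S$, and $\|w_m-\phi_{(-1)^mS}\|_{H^s}\leq C\gamma^m$.

To improve $\gamma$ to $\theta$, let $\tilde w_m\in\mathcal X$ be the multiple of $\pi_{\exp((-1)^{m+1}S)}w_m$ with mean one. By \eqref{cov}, this is again an orbit of $\Psi$. The operators $\pi_{\exp(\pm S)}$ are uniformly bounded on $H^s$, so $\|\tilde w_m-1\|_{H^s}\leq C\gamma^m$. From an index independent of $w$ onwards, the coordinates of $\tilde w_m$ are therefore defined, and \eqref{chart} gives
\[
\|\tilde z_{m+1}\|_{H^s}\leq(\theta+C\gamma^m)\|\tilde z_m\|_{H^s},\qquad\|\tilde S_{m+1}+\tilde S_m\|\leq C\|\tilde z_m\|_{H^s}.
\]
As $\prod_m(1+C\gamma^m/\theta)<\infty$, we get $\|\tilde z_m\|_{H^s}\leq C\theta^m$. Since $\tilde S_m\to0$, summing the second inequality gives $\|\tilde S_m\|\leq C\theta^m$. Transforming back completes the proof.
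\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
\textbf{Step 1.} If $\rho$ is bounded, the convergence in Theorem \ref{rough} holds in $H^s$.

By Theorem \ref{rough}, $\{h_m\}$ is precompact in $L^n$. Lemma \ref{diff} with $\eta=\lambda_0/2$ gives
\[
[h_{m+1}]\leq\tfrac12[h_m]+C .
\]
By \eqref{smooth}, $h_m\in C^1$ for some $m$. So $[h_m]$ is bounded from that index onwards, and $\sup_m\|h_m\|_\infty<\infty$ by \eqref{Morrey}. Applying \eqref{smooth} a fixed number of times, we see that $h_m$ is bounded in $H^{s+1}$ for large $m$. The claim follows, because $H^{s+1}$ embeds compactly in $H^s$.

\textbf{Step 2.} The uniform estimates.

We may assume that $1\leq\rho_K\leq M$. Then $1\leq T^m\rho_K\leq M^{i^m}$. Fix an even $m_0$ with $m_0(n-2)/2>s$. By \eqref{smooth}, $\Psi^{m_0}\rho_K$ lies in a compact set $\mathcal C\subseteq\mathcal X$ of positive functions, which depends only on $n$, $i$, $s$ and $M$.

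Let $w\in\mathcal C$. By Step 1, there are an even $m_1$ and $A\in SL(n)$, with $A=\Id$ if $i\leq n-2$, such that the multiple of $\pi_A^{-1}\Psi^{m_1}w$ with mean one lies in $\mathcal O$. The same $m_1$ and $A$ serve for all points in a neighbourhood of $w$, and finitely many such neighbourhoods cover $\mathcal C$.

Now apply Lemma \ref{local} and \eqref{cov}. Note that $w\mapsto w/\|w\|_{i+1}$ is Lipschitz on bounded subsets of $\mathcal X$. We obtain
\[
\|\rho_{K_m}-\rho_{E_m}\|_{H^s}\leq C\theta^m,\qquad m\geq m_0,
\]
with $C=C(n,s,M)$. Here $E=A\exp(S)B_n$, which is $B_n$ if $i\leq n-2$. This proves the estimates in $C^k$. The ellipsoid $E$ stays in a compact family depending only on $n$ and $M$. For $m<m_0$, the functions $\rho_{K_m}$ are bounded in terms of $n$ and $M$. So (1) and (2) hold for all $m\geq0$.

\textbf{Step 3.} The rates are optimal.

If $i\leq n-2$, take any non-zero $Y\in\Hh_2$. If $i=n-1$, take $Y(u)=\sum_ju_j^4-\frac3{n+2}\in\Hh_4$. In both cases $i\R Y=\mu Y$ with $|\mu|=\theta$. Let $\rho_K=1+\alpha Y$ with $\alpha>0$ small, and put $z_m=\Psi^m\rho_K-1$.

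Then $z_m\in Z$. For $i=n-1$, this holds because $z_m$ is invariant under the symmetries of the cube, while no non-zero element of $\Hh_2$ is. So \eqref{chart} gives
\[
z_{m+1}=i\R z_m+O(\|z_m\|_{H^s}^2).
\]
As in the proof of Lemma \ref{local}, it follows that $\|z_m\|_{H^s}\leq C\alpha\theta^m$, with $C$ independent of $\alpha$. In particular, $K_m\to B_n$. Moreover, uniformly in $m$,
\[
\mu^{-m}\int z_mY=\alpha\int Y^2+\sum_{l<m}\mu^{-l-1}O(\alpha^2\theta^{2l})=\alpha\int Y^2+O(\alpha^2).
\]
Since $\int(\rho_{K_m}-1)Y=\|1+z_m\|_{i+1}^{-1}\int z_mY$, for small $\alpha$ there is $c>0$ with $\|\rho_{K_m}-1\|_\infty\geq c\,\theta^m$ for all $m$.
\end{proof}

\vskip 10pt
\section{\bf Periodic points and Banach--Mazur estimates}\label{S4}

\begin{proof}[\bf Proof of Corollary \ref{periodic}]
Constants satisfy the equation for every $q$. By \eqref{cov}, radial functions of origin-symmetric ellipsoids satisfy it when $i=n-1$ and $q$ is even.

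Conversely, if $T^q\rho=c\rho$, then $h_{qm}=h_0$ for all $m$. Let $m\to\infty$ through even values. By Theorem \ref{rough}, $h_0=1$ if $i\leq n-2$, and $h_0=\rho_E$ if $i=n-1$. If $i=n-1$ and $q$ is odd, then odd values of $m$ give also $h_0=\rho_{E^\circ}$. Thus $E=E^\circ$, which forces $E=B_n$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{BM}]
Let $\theta=\frac3{n+1}$ and $M=\max\rho_K/\min\rho_K$. The ellipsoid $E$ in Theorem \ref{main} stays in a compact family depending only on $n$ and $M$. Hence, with $C=C(n,M)$,
\[
(1-C\theta^m)E_m\subseteq K_m\subseteq(1+C\theta^m)E_m\qquad\text{whenever }C\theta^m\leq\tfrac12 .
\]
For the boundedly many remaining $m$, we have $d_{BM}(I^mK,B_n)\leq M^{(n-1)^m}$. This proves the estimate with a constant depending only on $n$ and $M$.

For $A\in GL(n)$, the body $I^m(AK)$ is a linear image of $I^mK$. If $K$ is convex and origin-symmetric, John's theorem therefore allows us to assume that $M\leq\sqrt n$.
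\end{proof}

\end{document}
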